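\documentclass{amsart}
\usepackage{amssymb,amsmath,amscd}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{con}[equation]{Construction}
\newtheorem{fact}[equation]{Quotation}
\newtheorem{rem}[equation]{Remark}

\newcommand{\lra}{\longrightarrow}
\newcommand{\co}{\colon}
\newcommand{\smin}{\smallsetminus}
\newcommand{\hd}{\operatorname{hd}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\TOP}{\operatorname{TOP}}
\newcommand{\hocolim}{\operatorname*{hocolim}}
\newcommand{\rel}{^{\textup{rel}}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\sA}{\mathcal A}
\newcommand{\sC}{\mathcal C}
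\newcommand{\sF}{\mathcal F}
\newcommand{\sI}{\mathcal I}
\newcommand{\sK}{\mathcal K}
\newcommand{\sL}{\mathcal L}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\sS}{\mathcal S}
\newcommand{\sT}{\mathcal T}
\newcommand{\sV}{\mathcal V}
\newcommand{\sW}{\mathcal W}
\newcommand{\sZ}{\mathcal Z}

\begin{document}
\title{The connectivity of the Weiss--Williams map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weiss and Williams compare the structure space of a compact topological $m$-manifold with an infinite loop space made from algebraic $L$-theory and $K$-theory. Their estimate for the connectivity of the comparison map is about $m/3$, and it applies only at smoothable manifolds. For $m\ge7$ we show, without any smoothability assumption, that the map is $(m-3)$-connected. This is the best general bound. For $r$-connected manifolds, $1\le r\le m-4$, we show that the map is $(m+r-4)$-connected.
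\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec-intro}
Let $M$ be a compact topological $m$-manifold. A point of the structure space $\sS(M)$ is a compact $m$-manifold $M'$ with a homotopy equivalence $M'\to M$ which is a homeomorphism on boundaries. The space measures the difference between homeomorphisms and homotopy automorphisms of $M$. For $m\ge 5$, Weiss and Williams construct a map
\begin{equation}\label{eqn-main}
\varphi\co\sS(M)\lra \textup{fiber}\big[\,\Omega^{\infty+m}\mathbf{LA}_{\bullet\%}(M,\nu,m)\lra L_0(\ZZ)^{\pi_0M}\,\big].
\end{equation}
Here $\nu$ is the normal fibration and the inner arrow is their local degree. The spectrum $\Omega^m\mathbf{LA}_{\bullet\%}$ is the homotopy fiber of a map
\begin{equation}\label{eqn-LA}
\Omega^m\mathbf L_{\bullet\%}(M,\nu)\lra S^1\wedge\mathbf A_{\%}(M,\nu,m)_{h\ZZ/2},
\end{equation}
where $\mathbf L_{\bullet\%}$ and $\mathbf A_\%$ are the homotopy fibers of assembly in quadratic $L$-theory and in $A$-theory. Their main theorem \cite[11.4, 11.5]{WW} says that $\varphi$ is bijective on components, and that it is $(k+1)$-connected on the component of $M'$ provided the stabilization maps of topological concordance spaces
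\[ C(M'\times D^i)\lra C(M'\times D^{i+1}),\qquad i\ge0, \]
are $k$-connected. By Igusa's theorem \cite{Igusa} and smoothing theory, this holds for $k\le\min\{(m-7)/2,(m-4)/3\}$ if $M'$ is smoothable. They give no estimate for other $M'$, and they point out that such $M'$ can occur even when $M$ is smooth.

\medskip
Our main result, theorem~\ref{thm-main}, applies to every compact topological manifold $M$ of dimension $m\ge7$ and to all components of $\sS(M)$.
\begin{itemize}
\item[(i)] The map $\varphi$ is $(m-3)$-connected.
\item[(ii)] If $M$ is $r$-connected, where $1\le r\le m-4$, then $\varphi$ is $(m+r-4)$-connected. For $M=S^m$ it is $(2m-5)$-connected.
\item[(iii)] For $M=S^1\times D^{m-1}$ the map $\varphi$ is not $(m-2)$-connected.
\end{itemize}
So the smoothability hypothesis disappears and the general bound becomes optimal. For highly connected manifolds the algebraic description of $\sS(M)$ remains valid far beyond the dimension. Statement (ii) has no counterpart for smooth concordances, whose stable range is less than the dimension already for discs \cite{KRW}. We do not determine the best bound in (ii), and we do not treat $m=5,6$. Statement (iii) is a short deduction from a theorem of Budney and Gabai \cite{BG}.

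\medskip
Earlier work beyond Igusa's range concerns smooth or smoothable manifolds. Krannich \cite{Krannich} treats even-dimensional discs at large primes, and Krannich and Randal-Williams \cite{KRW} determine the rational stable range for discs. Goodwillie, Krannich and Kupers \cite{GKK} prove an integral stability theorem for smooth concordance embeddings of codimension at least three. They deduce the rational stable range for simply connected spin manifolds, and in \cite[\S4.2]{GKK} they give consequences for topological concordances. Their method compares the stable ranges of different manifolds; integrally, its starting point is still Igusa's theorem.

Lobo Fernandes and Mu\~noz-Ech\'aniz \cite[Thm.~C]{LM} show that smooth concordance stabilization is rationally $(d-5)$-connected for spin $d$-manifolds with fundamental group $\ZZ$. That theorem also asserts that the relative homotopy group in degree $d-4$ has infinite rank. By smoothing theory, \emph{this last assertion is incompatible with the top degree of theorem~\ref{thm-stab} below}. We have not located the source of the disagreement. Remark~\ref{rem-top} identifies the two steps of our proof which are needed only in that degree.

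\medskip
Several ideas in the proof come from elsewhere. Spaces of codimension zero submanifolds were used to study $h$-cobordisms by Waldhausen \cite{Wald}. Cutting along contractible spaces of surgery data is the method of \cite{MW}, \cite{GRW} and \cite{BP}. The comparison of automorphisms with self-embeddings is due to Weiss, and was applied to concordances in \cite{Krannich} and \cite{KRW}. Our discs have codimension as low as three, so general position does not make them disjoint. In its place we use an order-theoretic form of the sunny collapsing of Zeeman and Hudson \cite{Hudson}; Melikhov \cite{Melikhov} has a version of sunny collapsing for singular links. The result plays the role which Goodwillie's multiple disjunction lemma \cite{GoodwillieThesis} has in the smooth category.

\section{Outline of proof}\label{sec-outline}
Write $J=[-1,1]$. We have to estimate the connectivity of the stabilization map
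\[ s_M\co BC(M)\lra BC(M\times J) \]
for a compact $d$-manifold $M$. There are three ingredients.

The first is a \emph{separation lemma} (section~\ref{sec-sep}). Finitely many concordances of discs of codimension at least three can be straightened simultaneously, so that any two which were disjoint stay disjoint. Although this statement has no parameters, it implies that certain spaces of systems of discs are contractible (section~\ref{sec-tubes}). In particular $BC(M)$ is a homotopy colimit of spaces $BC(M_S)$, where $M_S$ has fewer handles of top index than $M$. This reduces the problem to manifolds with handles of index at most two, which are smoothable. It also accounts for the gain in (ii).

The second is a space of \emph{perforated submanifolds} of $N=M\times[0,1]$. These are compact codimension zero submanifolds which are specified only outside finitely many balls. The space is contractible. In section~\ref{sec-holes} we show that it stays contractible when only handles of index at most two are allowed.

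The third is a comparison of these restricted spaces for $N$ and $N\times J$. Suppose that $\pi_j(s_M)$ is the first relative homotopy group not yet known to vanish, and that $j\le d-3$. In that range, the only obstruction to destabilizing a family of thickened $2$-complexes comes from $h$-cobordisms on their boundaries (section~\ref{sec-thick}). This gives an invariant which takes every value in $\pi_j(s_M)$. By the Alexander trick it is insensitive to changes inside balls. It therefore factors through the relative homology of two contractible spaces, and $\pi_j(s_M)=0$. This last argument occupies sections~\ref{sec-setup} and~\ref{sec-proofs}.

\section{Conventions and quoted results}\label{sec-conv}
Manifolds are topological. Embeddings are locally flat unless they are called \emph{topological embeddings}. Put $I=[0,1]$. The group $C(M)$ consists of the homeomorphisms of $M\times I$ which are the identity near $M\times0\cup\partial M\times I$. By the Alexander trick, $C(D^d)$ is contractible. The map $s_M$ is product with $J$, followed by the usual identification of a square relative to one side with a square relative to three sides. It is natural for codimension zero embeddings.

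We write $\pi_i(f)$ and $H_i(f)$ for the relative groups of a map $f$. If a space $X$ comes with a stabilization map, $\pi_i\rel X$ and $H_i\rel X$ are the relative groups of that map. A map of semisimplicial spaces which is $(i-p)$-connected in each degree $p$ has an $i$-connected realization.

Let $X$ be compact with $\partial X=\partial_0X\cup\partial_1X$. We call $\partial_0X$ the \emph{incoming} boundary. We write $\hd(X,\partial_0X)\le k$ if $X$ is obtained from a collar on $\partial_0X$ by attaching handles of index at most $k$. If $\partial_0X$ is empty we write $\hd(X)\le k$ and call $X$ a \emph{$k$-handlebody}. Enlarging $\partial_0X$ by an $i$-handle within $\partial X$ costs one additional $(i+1)$-handle in $X$.

\begin{fact}\label{q-KS}
We use isotopy extension \cite{EK,Sieb} freely. From \cite{KS} we use transversality, handle decompositions and the $s$-cobordism theorem in dimensions at least six. By the product structure theorem, a codimension zero submanifold of a smooth manifold can be smoothed together with its faces, if these have dimension at least five. In dimensions at least six, the obstructions to existence of PL structures, and to their uniqueness up to arbitrarily small isotopy, lie in $H^4(-;\ZZ/2)$ and $H^3(-;\ZZ/2)$. There are relative forms of these statements.

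If $\dim X=n\ge6$ and $k\ge3$, then $\hd(X,\partial_0X)\le k$ if and only if $(X,\partial_1X)$ is $(n-k-1)$-connected \cite{WallConn}. We call this \emph{Wall's criterion}. A $2$-handlebody of dimension at least seven is smoothable, and it is the product of a $2$-handlebody with $I$ \cite{WallThick}.
\end{fact}

\begin{fact}\label{q-approx}
Let $Y$ be a PL manifold of dimension at least $\max\{p+3,6\}$. Locally flat $p$-discs in $Y$ can be made PL by small ambient isotopies. Let $f\co D^p\to Y$ be a topological embedding with $f^{-1}(\partial Y)=\partial D^p$ which is PL near $\partial D^p$. Then $f$ can be approximated by PL embeddings which agree with it near $\partial D^p$. Given $\varepsilon>0$, any two locally flat embeddings which agree with $f$ near $\partial D^p$, and are sufficiently close to $f$, are related by an ambient $\varepsilon$-isotopy fixed near $\partial Y$. See \cite{Miller}, \cite{Bryant}, \cite{Edwards} and \cite[ch.~5]{DV}. Locally flat ball pairs of such dimension and codimension are unknotted \cite{Stallings,Rushing}.
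\end{fact}

\begin{fact}\label{q-conc}
Let $Z$ be a smooth $d$-manifold, $d\ge6$, obtained from $Z_0$ by attaching handles of index $c\ge3$. Let $E=C(Z)/C(Z_0)$, and let $E^{\textup{sm}}$ be the smooth analogue.
\begin{itemize}
\item[(a)] $E$ is $(c-3)$-connected, so $BC(Z_0)\to BC(Z)$ is $(c-2)$-connected \cite{BLR}.
\item[(b)] $E^{\textup{sm}}\to E$ is $c$-connected. This is smoothing theory \cite{BL}, together with the fact that $\TOP(d)/\textup O(d)\to\TOP/\textup O$ is $(d+1)$-connected \cite[Essay~V]{KS}.
\item[(c)] The stabilization map of $E^{\textup{sm}}$ is $(d+c-5)$-connected \cite[Thm.~A]{GKK}.
\item[(d)] For a single handle with $c\ge5$, there is an isomorphism $\pi_{c-2}E\cong\tilde H_0(\Omega Z)$. It is natural for codimension zero inclusions of manifolds containing the handle. For $E^{\textup{sm}}$ see \cite[\S3]{GoodwillieCalc} or \cite[\S\S2--3]{GKK}; then use (b).
\end{itemize}
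\end{fact}

\begin{fact}\label{q-emb}
Let $V$ and $Z$ be smooth $n$-manifolds with a common piece of boundary $A$, and suppose that $V$ has smooth handles of index at most $\kappa\le n-3$ relative to $A$. Let $\Emb(V,Z)\to\Bun(V,Z)$ be the derivative, from embeddings to tangent bundle maps, both relative to $A$. Its homotopy fiber over a bundle map covering $f$ has a $(2n-3\kappa-3)$-connected map, natural in $Z$, to a space of sections. The sections are defined on the space of unordered pairs of distinct points of $V$, and they are prescribed near the diagonal and near $A$. The fiber over $\{x,y\}$ is the homotopy fiber over $(fx,fy)$ of $Z^2\smin\textup{diagonal}\to Z^2$. See \cite{GW}, \cite{GKW} and \cite{GK}. For $n\ge6$, the topological derivative has the same homotopy fiber over a linear bundle map as the smooth one \cite{BL}, \cite[Essay~V]{KS}.
\end{fact}

\begin{fact}\label{q-stalk}
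Our moduli spaces are sheaves on the category of smooth parameter manifolds. A section is a topologically locally trivial family. By isotopy extension, it is locally the image of a constant family under a continuous family of ambient homeomorphisms. Evaluation on extended simplices turns such a sheaf into a space, whose homotopy groups are concordance classes of families \cite[\S2]{MW}. The same construction applies to simplicial presheaves, in particular to nerves of sheaves of posets.

The \emph{stalks} consist of germs at $0$ of families over $\RR^l$, for $l\ge0$. A map of simplicial presheaves which is a weak equivalence on all stalks induces a weak equivalence of the associated spaces. Indeed the construction preserves homotopy colimits and takes a manifold to its homotopy type. So it inverts hypercovers \cite{DI}, and therefore local equivalences \cite{DHI}.
\end{fact}

\section{Separating discs}\label{sec-sep}
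By a \emph{deformation} of a finite family of submanifolds we mean an ambient isotopy for each member, such that any two members which are disjoint initially are disjoint at all times.

\begin{lem}\label{lem-straight}
Let $\Sigma$ be a compact manifold of dimension $d\ge6$. Let $D_v\subset\Sigma$ be finitely many disjoint properly embedded $p$-discs, $p\le d-3$. Let $e_v\co D_v\times I\to\Sigma\times I$ be proper embeddings with product neighborhoods. Suppose that $e_v^{-1}(\Sigma\times1)=D_v\times1$ and that $e_v$ is the inclusion near $D_v\times0\cup\partial D_v\times I$. Then there is a deformation, fixed near $\Sigma\times0\cup\partial\Sigma\times I$, which takes each $e_v$ to the inclusion.
\end{lem}

\begin{proof}
Let $Z$ be the union of $\Sigma\times[0,\delta]$ and $O\times I$, where $O$ is a closed collar on $\partial\Sigma$. Choose it so thin that $e_v$ is the inclusion on $e_v^{-1}(Z)=(D_v\times I)\cap Z$. Write $e\co D\times I\to\Sigma\times I$ for the disjoint union of the $e_v$. Form a bipartite graph $\Gamma$ with vertex set $D\amalg\Sigma$. It has one edge for each point $(u,t)$ outside $e^{-1}(Z)$, joining $u$ to the $\Sigma$-coordinate of $e(u,t)$. By lemma~\ref{lem-gp}, after a small deformation $\Gamma$ is a forest whose simple paths have bounded length.

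\emph{An order on $\Sigma\times I$.} The vertices of $\Gamma$ label oriented \emph{lines}, namely $e(u\times I)$ for $u\in D$ and $y\times I$ for $y\in\Sigma$. A \emph{step} leads from a point to a later point on the same line. Write $z\preceq z'$ if a finite sequence of steps, possibly empty, leads from $z$ to $z'$.

Consecutive steps with the same label can be merged. After that, a sequence of steps outside $Z$ determines a walk without backtracking in $\Gamma$, passing through the labels in order. (Where two lines of the first kind meet, the walk passes through the vertex in $\Sigma$ below the meeting point.) Such sequences therefore have bounded length. A step which ends in $Z$ begins in $Z$ and is vertical. It follows that every relation $z\preceq z'$ is realized by a bounded number of steps. By compactness, $\preceq$ is a closed relation. It is antisymmetric, because a closed sequence of steps would lie outside $Z$ and could be merged cyclically and then repeated indefinitely.

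In a compact Hausdorff space with a closed partial order, a closed lower set and a disjoint closed upper set are separated by a continuous increasing function to $I$ \cite{Nachbin}. Points of $\Sigma\times0$ are minimal and points of $\Sigma\times1$ are maximal. So for each $z\prec z'$ there is such a function which is $0$ at $z$ and on $\Sigma\times0$, and $1$ at $z'$ and on $\Sigma\times1$. By second countability, countably many of these functions distinguish all strictly ordered pairs. A weighted sum of them is a continuous function $\theta\co\Sigma\times I\to I$ which increases strictly from $0$ to $1$ along every line.

\emph{Making $e$ level-preserving.} For $s\in I$ define homeomorphisms
\[ \Theta_s(y,t)=\big(y,(1-s)t+s\theta(y,t)\big),\qquad \psi_s(u,t)=\big(u,(1-s)t+s\theta e(u,t)\big). \]
The maps $\Theta_se\psi_s^{-1}$ are the inclusion on $\psi_s(e^{-1}Z)$, and by isotopy extension they define a deformation. For $s=1$ the map is level-preserving. So we may assume $e_v(u,t)=(g_{v,t}(u),t)$. Here $e_v$ is locally flat, but for $0<t<1$ we know only that $g_{v,t}$ is a topological embedding.

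\emph{Straightening.} Each $g_{v,t}(D_v)$ has a neighborhood with a PL structure in which $g_{v,t}$ is PL near $\partial D_v$. Indeed the obstruction lies in $H^4(D_v,\partial D_v;\ZZ/2)$, is independent of $t$, and vanishes for $t=0$. Apply~\ref{q-approx} at the points of a fine subdivision of $I$, keeping $g_{v,0}$ and $g_{v,1}$ as they are. We obtain an ambient isotopy $G_{v,t}$ of $\Sigma$, equal to the identity near $\partial\Sigma$ and for small $t$, such that $G_{v,t}|D_v$ is as close to $g_{v,t}$ as we please and $G_{v,1}|D_v=g_{v,1}$.

The track $e'_v(u,t)=(G_{v,t}(u),t)$ lies in a thin product neighborhood of $e_v$ and has the same boundary as $e_v$. Discard the part of this neighborhood lying over a small collar where both maps are the inclusion. In the remaining ball, unknotting and the Alexander trick give an isotopy from $e_v$ to $e_v'$ relative to the boundary. Finally the embeddings $(u,t)\mapsto(G_{v,st}(u),t)$, for $s\in I$, connect $e'_v$ to the inclusion. With sufficiently thin neighborhoods, both operations preserve disjointness.
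\end{proof}

Let $Y$ be a compact smoothable manifold of dimension $n\ge7$, with $\partial Y=\partial_0Y\cup\partial_1Y$. A \emph{disc} in $Y$ will be a properly embedded $D^q$ with boundary in the interior of $\partial_1Y$. A \emph{half-disc} is a properly embedded $D^{q-1}\times I$ which meets $\partial_0Y$ in its \emph{foot} $D^{q-1}\times0$ and is transverse to the corner. In both cases we assume a product neighborhood. The codimension is $c=n-q$.

\begin{lem}\label{lem-sep}
Suppose that $c\ge3$ and $\hd(Y,\partial_0Y)\le c$. Any finite family of discs of codimension $c$ has a deformation, preserving $\partial_0Y$, to a pairwise disjoint family. If $n\ge8$, the same holds for half-discs with feet in a union $P$ of components of $\partial_0Y$ such that $\hd(P)\le c$.
\end{lem}

\begin{proof}
Choose a PL structure, and make the members $D_v$ of the family PL and in general position. If $2q<n$ we are done. Otherwise $q\ge4$.

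Begin with half-discs whose feet are already disjoint; here the conditions on $P$ and $n\ge8$ are not needed. The manifold $Y$ is a regular neighborhood of $\partial_0Y\cup K$, where $\dim K\le c$. In general position $K$ meets each $D_v$ in finitely many interior points, which lie on no other member. A thin regular neighborhood $Y_1$ of $\partial_0Y\cup K$ meets $D_v$ in a collar on its foot and finitely many balls. Connect these in the pattern of a tree, by arcs in $D_v$ which miss the other members.

The complement of $Y_1$ is a collar. So each arc, together with an arc in the frontier of $Y_1$, bounds a $2$-disc in that complement. Since $c\ge3$, these $2$-discs can be chosen embedded and disjoint, and meeting $\bigcup D_v$ only in the given arcs. Their union with $Y_1$ collapses to $Y_1$. A thin regular neighborhood $Y_0$ of this union again has a collar as its complement. The intersections $Y_0\cap D_v$ are pairwise disjoint collars on the feet. What remains of the $D_v$ outside $Y_0$ is a family as in lemma~\ref{lem-straight}, and straightening makes it disjoint.

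For a family of discs, add to $\partial_0Y$ a small ball about one point of each $\partial D_v$, missing the other members. This reduces to the case just treated. For general half-discs, first separate the feet, which are discs in $P$. Extend these isotopies over a collar on $P$, so thin that disjoint half-discs stay disjoint. Again we are in the first case.
\end{proof}

\begin{lem}\label{lem-trivial}
Suppose that $k\ge2$ and $\hd(Y,\partial_0Y)\le k$. Remove an open product neighborhood of a disc of codimension $k+1$. The result satisfies $\hd\le k$, both relative to $\partial_0Y$ and relative to the union of $\partial_0Y$ and the new frontier.
\end{lem}

\begin{proof}
The disc is isotopic to a small standard disc near $\partial_1Y$. For $q=0$ this is clear. For $q>0$, proceed as in the previous proof. Now $K$ misses the disc, so no arcs are needed, and straightening gives the claim. Removing a standard disc adds one trivial $k$-handle. If its frontier is counted as incoming, it adds one $1$-handle instead.
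\end{proof}

\section{Systems of tubes}\label{sec-tubes}
A \emph{tube} is a parametrized product neighborhood $t\co D\times D^c\to Y$ of a disc, its \emph{core}. \emph{Half-tubes} are defined likewise from half-discs. We obtain a \emph{parallel} tube by extending $t$ to $D\times\RR^c$ and restricting to $D\times\Delta$, for a round ball $\Delta$. A \emph{system} is a finite set of tubes, or of half-tubes, with disjoint images. Systems are ordered by inclusion. We write $Y\smin\sigma$ for the closure of the complement of a system $\sigma$.

\begin{lem}\label{lem-contig}
Consider a class of tubes or half-tubes in $Y$ which is closed under parallels and under a given group of ambient isotopies. Suppose that every finite family of cores, after a small parallel displacement, has a deformation by such isotopies to a disjoint family. Let $\sA$ be a nonempty poset of systems which is closed under enlargement and under isotopy of systems. Then every stalk of $\sA$ is contractible.
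\end{lem}

\begin{proof}
Let $F$ be a finite subposet of a stalk. Call two of its tubes \emph{adjacent} if they are distinct and belong to a common system in $F$. For each germ $t$ choose a constant thin tube $t'$, parallel to the value of $t$ at $0$ and just outside it. We can arrange that $t'$ misses $t$, and misses $u$ and $u'$ whenever $u$ is adjacent to $t$.

Choose a deformation $\phi_{t,s}$ which separates the cores of the $t'$. Make the $t'$ so thin that adjacent ones stay disjoint, and all are disjoint in the end. Choose two disjoint parallel tubes $t^0,t^1$ inside $t'$. For a fine subdivision $0=s_0<\dots<s_l=1$ put
\[ a_{-1}(t)=t,\qquad a_i(t)=\phi_{t,s_i}\circ t^{\,i\bmod2}\quad(0\le i\le l). \]
If $u$ is equal or adjacent to $t$, then $a_i(t)$ and $a_{i+1}(u)$ are disjoint. The inclusions
\[ a_i(\sigma)\subset a_i(\sigma)\cup a_{i+1}(\sigma)\supset a_{i+1}(\sigma) \]
therefore give a homotopy from the inclusion of $F$ to the map $a_l$. The image of $a_l$ has an upper bound, the system of all $a_l(t)$.
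\end{proof}

The argument is unchanged if the tubes are required to protrude through $\partial_1Y$ into a larger manifold. In that case we choose the $t'$ to protrude very little.

\medskip
Let $M=M_0\cup(D^c\times D^{d-c})$ be a compact $d$-manifold with a handle of index $c\ge3$, where $d\ge6$. For a nonempty finite set $S$ of disjoint round balls in the interior of $D^c$, let $M_S$ be the closed complement in $M$ of the $\Delta\times D^{d-c}$ with $\Delta\in S$. It is obtained from $M_0$ by attaching $|S|-1$ handles of index $c-1$.

\begin{prop}\label{prop-descent}
The map $\hocolim_S BC(M_S)\to BC(M)$ is a weak equivalence.
\end{prop}

\begin{proof}
Let $E(S)$ be the space of concordance embeddings of $\bigcup_{\Delta\in S}\Delta\times D^{d-c}$ in $M$. The complement of such an embedding is an $s$-cobordism on $M_S$, because $c\ge3$. So $C(M)$ acts transitively on $E(S)$, and $E(S)$ is the homotopy fiber of $BC(M_S)\to BC(M)$. We have to show that $\hocolim_S E(S)$ is contractible. Its stalks are the nerves of the posets of germs of nonempty systems of half-tubes in $M\times I$, each half-tube being a concordance embedding of some $\Delta\times D^{d-c}$. After a small displacement the balls $\Delta$ have distinct centers, and lemma~\ref{lem-straight} separates the cores. Now apply lemma~\ref{lem-contig} and~\ref{q-stalk}.
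\end{proof}

The homotopy colimit can be written as the realization of a semisimplicial space, whose $p$-simplices are the disjoint union of the $BC(M_S)$ with $|S|=p+1$. It is compatible with stabilization. Induction on the top index, and on the number of handles of that index, gives the following.

\begin{cor}\label{cor-descent}
Let $d\ge6$.
\begin{itemize}
\item[(i)] If $s_L$ is $j$-connected for all $d$-dimensional $2$-handlebodies $L$, then $s_M$ is $j$-connected for all compact $d$-manifolds $M$.
\item[(ii)] If $s_M$ is $(j-1)$-connected for all compact $d$-manifolds $M$, then each $H_j(s_M)$ is generated by the images of the $H_j(s_L)$, where $L$ runs through the $d$-dimensional $2$-handlebodies in the interior of $M$. \qed
\end{itemize}
\end{cor}

For the second application, let $X$ be compact and smoothable of dimension $n\ge8$. Suppose that $\partial X=P\cup\Sigma\cup P'$ with $P$ and $P'$ disjoint, and that
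\[ \hd(X,P)\le k+1,\qquad \hd(P')\le k,\qquad 2\le k\le n-1. \]
Put $\partial_0X=P\cup P'$. We consider tubes and half-tubes of codimension $c=k+1$, the latter with feet in $P$.

\begin{prop}\label{prop-cuts}
The following posets have contractible stalks:
\begin{itemize}
\item[(i)] the systems $\sigma$ of tubes with $\hd(X\smin\sigma,P)\le k$;
\item[(ii)] the systems $\sigma$ of half-tubes with $\hd(P\smin\sigma)\le k$, provided $k\le n-2$ and $\hd(P)\le k+1$.
\end{itemize}
\end{prop}

\begin{proof}
Both posets are closed under isotopy, and by lemma~\ref{lem-trivial} under enlargement. Lemma~\ref{lem-sep} applies since $\hd(X,P\cup P')\le c$. In view of lemma~\ref{lem-contig}, it remains to show that they are nonempty.

For (i) take the $c$-handles of $(X,P)$. The boundaries of their cocores have codimension $k+1$ in $\Sigma\cup P'$, so they can be moved off $P'$, which has a $k$-dimensional spine. For (ii) take the cocores of the $c$-handles of $P$. They have codimension $k+1$, while the attaching spheres of $(X,P)$ have dimension at most $k$. So they extend as products through $X$, missing all its handles. Their far ends can be moved off $P'$ as before.
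\end{proof}

\section{Perforated submanifolds}\label{sec-holes}
Let $N$ be a compact smooth manifold of dimension $n\ge8$.

\begin{defn}\label{defn-W}
A \emph{perforated submanifold} of $N$ is a pair $x=(U,V)$ of compact subsets of the interior of $N$. Here $U$ is a finite disjoint union of $n$-balls, the \emph{holes}. The set $V$ is a codimension zero submanifold of the closed complement of $U$, transverse to $\partial U$. We write $P=V\cap\partial U$, and $\Sigma$ for the rest of $\partial V$, the \emph{frontier}.

We put $x\le x'$ if each hole of $x$ is a hole of $x'$ or lies in the interior of one, $V$ is transverse to $\partial U'$, and $V'$ is the part of $V$ outside the interior of $U'$. The closure $X$ of $V\smin V'$ is the \emph{layer} of $x\le x'$. Its incoming boundary is $X\cap P$. Locally trivial families of chains $x_0\le\dots\le x_p$ form the nerve of a sheaf of posets $\sW(N)$.
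\end{defn}

Let $\sW^{a,b}(N)$ be the subposet whose elements satisfy $\hd(V,P)\le a$ and $\hd(P)\le b$, and whose relations satisfy $\hd(X,X\cap P)\le a$. We call this \emph{condition $(a,b)$}. It is vacuous for $(a,b)=(n,n-1)$.

There is a \emph{complementary condition} $(a,b)$. For this, replace $V$ throughout by the closure $V^*$ of $N\smin(U\cup V)$, replace $P$ by $P^*=V^*\cap\partial U$, and count $\partial N$ as part of the incoming boundary of $V^*$. Let $\sV(N)$ be the subposet defined by condition $(2,2)$ and the complementary condition $(n-3,n-4)$.

\begin{rem}\label{rem-V}
In the presence of condition $(2,2)$, the complementary condition $(n-3,n-4)$ says exactly that the inclusions
\[ P\to\partial U,\qquad V\to\overline{N\smin U},\qquad X\to\overline{U'\smin U} \]
are $2$-connected. Indeed, by Wall's criterion it says that the three complements are $2$-connected relative to their frontiers. (For a layer, use the condition on $P'^*$ to replace the union of the frontier with $P'^*$ by the frontier alone.) The manifolds $P$, $V$ and $X$ are themselves $2$-connected relative to their frontiers. So van Kampen's theorem and excision in universal covers give the equivalence.
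\end{rem}

\begin{thm}\label{thm-contractible}
The space $\sV(N)$ is contractible.
\end{thm}

The proof consists of four lemmas. Two of them use the following device.

\begin{con}\label{con-moves}
A \emph{move} on a chain $\xi=(x_0\le\dots\le x_p)$ consists of a ball $B$ and an alteration of $V_0$ in a compact part of the interior of $B$. The ball must lie in the interior of $N$, be transverse to $V_0$, and miss $U_0$ and all the $\partial U_i$. Moves may carry further data.

Let $\sT\subset\sW(N)$ be a subsheaf of posets. Suppose that to each chain $\xi$ in $\sT$ we assign a poset $\sA(\xi)$ of finite sets of moves with disjoint balls. The assignment is to be compatible with families and with simplicial operators; when $x_0$ is dropped, the moves inside $U_1$ are discarded. Suppose also that $\sA(\xi)$ is contractible for each germ $\xi$.

Let a $p$-simplex of $\sZ$ consist of a chain $\xi$ and elements
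\[ \sigma_p\subset\dots\subset\sigma_0\subset\sigma^0\subset\dots\subset\sigma^p \]
of $\sA(\xi)$. This is the diagonal of a bisimplicial presheaf, built from the posets of intervals in the $\sA(\xi)$. By~\ref{q-stalk}, the forgetful map $f\co\sZ\to\sT$ is a weak equivalence.

There are two more maps $g,g^+\co\sZ\to\sW(N)$. To obtain the $i$-th vertex of $g$, start with $x_i$, carry out the moves in $\sigma_i$, and turn the balls of $\sigma^i\smin\sigma_i$ into holes. For $g^+$, turn all the balls of $\sigma^i$ into holes. Moves inside $U_i$ are ignored in both cases. We have $f\le g^+\ge g$ on each vertex, so $f$ and $g$ are homotopic.
\end{con}

\begin{lem}\label{lem-top}
The space $\sW(N)$ is contractible.
\end{lem}

\begin{proof}
We use induction on the top index of a handle decomposition of $N$, and on the number of handles of that index. If $N$ is a disjoint union of balls, every finite subset of a stalk has an upper bound $(U,\emptyset)$. Otherwise let $D^i\times D^{n-i}$ be the last handle, $i\ge1$. For $y$ in the interior of $D^i$, call $y\times D^{n-i}$ a \emph{fiber}.

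Let $\sT$ consist of the elements whose holes miss some fiber. The inclusion $\sT\to\sW(N)$ is a weak equivalence in each simplicial degree $p$. To see this, trivialize a family of chains over a disc, and use an ambient isotopy which shrinks each ball of $U_p$ within itself. This preserves membership in $\sT$, and eventually the holes are too small to meet all fibers.

For a chain in $\sT$, consider moves equipped with a round ball $\Delta$ in the interior of $D^i$. We require that $B$ lie over the interior of $\Delta$, that $U_p$ miss all fibers over $\Delta$, and that the altered $V_0$ miss the fiber over the center of $\Delta$. Let $\sA(\xi)$ consist of the nonempty finite sets of such moves with disjoint balls $\Delta$.

Every $\Delta$ whose fibers miss $U_p$ supports a move. Namely, by transversality we can choose two nested balls over $\Delta$, transverse to $V_0$ and containing its intersection with the central fiber in their interiors, and remove the inner one from $V_0$. The set of all $y$ whose fiber misses $U_p$ is open and nonempty, so it is not covered by finitely many compact balls inside it. Hence any finite subset of $\sA(\xi)$ is compatible with one further move, and $\sA(\xi)$ is contractible.

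By construction~\ref{con-moves}, the identity of $\sW(N)$ factors up to homotopy through the union, over all $y$, of the subspaces of chains which miss the fiber over $y$ altogether. A finite intersection of these subspaces has the form $\sW(N_S)$, where $N_S$ has fewer $i$-handles than $N$ and no handles of higher index. By induction all these intersections are contractible, and so is the union.
\end{proof}

\begin{lem}\label{lem-A}
For $2\le k\le n-1$, the inclusion $\iota\co\sW^{k,k}\to\sW^{k+1,k}$ is a weak equivalence.
\end{lem}

\begin{proof}
Put $c=k+1$ and $q=n-c$. The \emph{pieces} of a chain are its consecutive layers and $V_p$. Consider embeddings $t\co 2D^q\times2D^c\to N$, missing $U_0$ and the $\partial U_i$, with $t^{-1}(V_0)=D^q\times2D^c$. Each defines a move. Its ball is the image of $t$, and the alteration drills out the tube $t(D^q\times D^c)$. Let $\sA(\xi)$ consist of the sets of moves after which every piece has $\hd\le k$ relative to its incoming boundary. This is compatible with simplicial operators. It is contractible by proposition~\ref{prop-cuts}(i), applied to each piece.

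The ball $B$ of a move meets $V_0$ in a ball, and meets the drilled $V_0$ in $S^k\times D^{q+1}$. Its boundary meets $V_0$ in $S^k\times D^q$. All three are $k$-handlebodies. The other pieces which occur in $g$ are obtained from drilled pieces by removing further tubes, whose frontiers count as incoming. So by lemma~\ref{lem-trivial} the map $g$ lands in $\sW^{k,k}$. The other pieces which occur in $g^+$ are drilled pieces with copies of $S^k\times D^q$ added to the incoming boundary. So $g^+$ and the two homotopies land in $\sW^{k+1,k}$.

Thus $\iota g$ is homotopic to the weak equivalence $f$. The empty set of moves defines $z\co\sW^{k,k}\to\sZ$ with $gz=\textup{id}$ and $fz=\iota$. It follows that $gf^{-1}$ is a homotopy inverse for $\iota$.
\end{proof}

\begin{lem}\label{lem-B}
For $2\le k\le n-2$, the inclusion $\sW^{k+1,k}\to\sW^{k+1,k+1}$ is a weak equivalence.
\end{lem}

\begin{proof}
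We work in a stalk. By Quillen's theorem A, it suffices to show for each $x$ that the poset $\sC$ of all $x'\ge x$ with $\hd(P')\le k$ is contractible. Let $\sA$ be the contractible poset of systems of half-tubes in $V$ from proposition~\ref{prop-cuts}(ii). Relate $\sigma\in\sA$ to $x'\in\sC$ if $\sigma$ lies in the interior of $U'$. This relation persists when $\sigma$ decreases or $x'$ increases. So $\sA\simeq\sC$, provided each element of either poset is related to a contractible subposet of the other \cite[1.8]{Quillen}.

For fixed $x'$ this is proposition~\ref{prop-cuts}(ii), applied to the layer. Now fix $\sigma$. Replace each hole met by $\sigma$ with a thin neighborhood of its union with the attached half-tubes. These neighborhoods are again disjoint balls, so we get an element $x_\sigma\ge x$. The layer is a collar, and $P_\sigma\cong P\smin\sigma$.

Let $Y$ be $V$ or a layer containing $\sigma$, and let $\partial_1Y$ be the part of its boundary which is not incoming. Removing the half-tubes from $Y$ and $\partial_1Y$ changes neither components nor fundamental groups, since the codimension is at least three. By excision it does not change the relative homology, with any local coefficients. By Wall's criterion, the condition $\hd\le k+1$ is preserved. Hence $x_\sigma\in\sC$. If it is thin enough, it is a lower bound for any given finite set of elements related to $\sigma$. So these elements form a contractible poset.
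\end{proof}

\begin{lem}\label{lem-both}
Lemmas~\ref{lem-A} and~\ref{lem-B} hold for the complementary conditions. They also hold as stated when the complementary condition $(n-3,n-4)$ is imposed throughout.
\end{lem}

\begin{proof}
For the first claim, interchange $V$ and $V^*$ in the proofs. For the second, note that $q=n-k-1\le n-3$. Drilling a tube out of $V$ attaches a $q$-handle to $V^*$. A new hole in lemma~\ref{lem-A} adds $S^{q-1}\times D^c$ to $P^*$. The part of $V^*$ inside it is a collar on that, with or without the $q$-handle. A half-tube in lemma~\ref{lem-B} adds a $(q-1)$-handle to $P^*$ and to the new complementary layer. These enlargements of $P^*$ cost handles of index at most $q$ in the adjoining pieces. So all the constructions respect the complementary condition $(n-3,n-4)$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-contractible}]
Start with lemma~\ref{lem-top}. Use lemmas~\ref{lem-A} and~\ref{lem-B} alternately, in the forms given by lemma~\ref{lem-both}. First lower the complementary condition from $(n,n-1)$ to $(n-3,n-4)$. Then lower the other condition from $(n,n-1)$ to $(2,2)$.
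\end{proof}

\section{Thickenings and stabilization}\label{sec-thick}
Let $Z$ be a compact smoothable manifold of dimension $n\ge7$. Let $A\subset\partial Z$ be compact of codimension zero, and let $\kappa\in\{2,3\}$. We write $\sP_\kappa(Z,A)$ for the space of compact codimension zero submanifolds $V\subset Z$ which meet $\partial Z$ transversely in $A$, have $\hd(V,A)\le\kappa$, and for which $V\to Z$ is $2$-connected. Let $\Sigma$ be the frontier of $V$.

Suppose that $Z\times J\subset Z'$ is an $(n-1)$-connected inclusion of smoothable $(n+1)$-manifolds, and that $Z\times J$ meets $\partial Z'$ in $\partial Z\times J$. Then $V\mapsto V\times J$ is a stabilization map
\[ \sP=\sP_\kappa(Z,A)\lra\sP_\kappa(Z',A\times J). \]
The frontier of $V\times J$ is $\Sigma'=\Sigma\times J\cup V\times\partial J$. We think of $BC(\Sigma)$ as the space of submanifolds isotopic to $V$ within a bicollar of $\Sigma$. On that space, stabilization is $s_\Sigma$ followed by the map induced by $\Sigma\times J\subset\Sigma'$.

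\begin{prop}\label{prop-thick}
The stabilization map of $\sP$ is bijective on components. At each $V$, the map
\[ \pi_i\big(BC(\Sigma'),BC(\Sigma)\big)\lra\pi_i\rel\sP \]
is onto for $1\le i\le n-2\kappa+1$ and bijective for $2\le i\le n-2\kappa$.
\end{prop}

\begin{proof}
All maps are relative to $A$, and we may assume that $Z$ is connected. First let $Z_1\subset Z$ be a $2$-connected codimension zero inclusion, with $A\subset\partial Z_1$. We claim that
\begin{equation}\label{eqn-square}
\CD \Emb(V,Z_1) @>>> \Emb(V,Z)\\ @VVV @VVV\\ \map(V,Z_1) @>>> \map(V,Z)\endCD
\end{equation}
is $(n-2\kappa)$-cartesian. The corresponding square with $\Bun$ in place of $\Emb$ is cartesian. So we have to compare the homotopy fibers of the two derivative maps, over any point of $\Bun(V,Z_1)$.

By smoothing theory, that point is linear for some smooth structure on $V$. This structure has smooth handles of index at most $\kappa$. For $\kappa=3$ this is Wall's criterion, and for $\kappa=2$ the structure is unique because $\TOP/\textup O$ is $2$-connected. Now~\ref{q-emb} applies. The fiber which occurs there is simply connected. By the Thom isomorphism, its reduced homology in degree $l$ is $H_{l+1-n}(\Omega Z)$. As $\Omega Z_1\to\Omega Z$ is $1$-connected, the map of these fibers is $n$-connected. The base has relative homotopy dimension at most $2\kappa$, so the map of section spaces is $(n-2\kappa)$-connected. Since $2n-3\kappa-3>n-2\kappa$, the claim follows.

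Next, the components of $\sP$ correspond to the simple homotopy types, relative to $A$ and over $Z$, of relative $\kappa$-complexes with a $2$-connected map to $Z$. Each type occurs, by general position. If $V$ and $V_1$ have the same type, apply~\eqref{eqn-square} with $Z_1=V_1$. It gives an isotopy of $V$ into $V_1$ after which the inclusion is a simple equivalence. By the $s$-cobordism theorem, $V$ and $V_1$ are isotopic. The same description holds for $Z'$, and $n-1\ge\kappa+2$. This proves the statement on components.

Let $G$ be the monoid of self-embeddings of $V$ which are simple equivalences, and $G^h$ the monoid of all simple self-equivalences. By isotopy extension and the $s$-cobordism theorem, $\TOP(V)\to G$ is onto on components and has homotopy fiber $C(\Sigma)$. The component of $V$ in $\sP$ is a component of $\Emb(V,Z)/\TOP(V)$. Restricting to the relevant components, we get a homotopy fiber sequence
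\[ BC(\Sigma)\lra\sP\lra\sO=\Emb(V,Z)_{hG}, \]
compatible with stabilization. Put $\sO^h=\map(V,Z)_{hG^h}$. The loop spaces of $\sO$ and $\sO^h$ are corresponding unions of components of the horizontal homotopy fibers in~\eqref{eqn-square}, with $Z_1=V$. So $\sO\to\sO^h$ is $(n-2\kappa+1)$-connected. The same map for $Z'$ is $(n-2\kappa+2)$-connected. The stabilization map of $\sO^h$ is $(n-1-\kappa)$-connected, and $n-1-\kappa\ge n-2\kappa+1$. Hence the stabilization map of $\sO$ is $(n-2\kappa+1)$-connected. The exact sequence of relative homotopy groups completes the proof.
\end{proof}

The manifold $\Sigma'$ is obtained from $\Sigma\times J$ by attaching handles of index at least $n-\kappa$. So~\ref{q-conc}(a) gives:

\begin{cor}\label{cor-thick}
The map $\pi_i(s_\Sigma)\to\pi_i\rel\sP$ is onto for $1\le i\le n-\kappa-2$. \qed
\end{cor}

\begin{lem}\label{lem-double}
Let $L$ be a connected $2$-handlebody of dimension $d\ge7$. Put $V=L\times I$ and identify $L$ with $L\times0$. For $2\le j\le d-3$, the map
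\[ \pi_j(s_L)\lra\pi_j\big(BC(\partial(V\times J)),BC(\partial V)\big) \]
is an isomorphism.
\end{lem}

\begin{proof}
Put $E=C(\partial V)/C(L)$ and $E'=C(\partial(V\times J))/C(L\times J)$. The map in question is part of an exact sequence, preceded by $\pi_j(E',E)$ and followed by $\pi_{j-1}(E',E)$. The double $\partial V$ is obtained from $L$ by attaching the duals of the handles of $L$, and similarly for $L\times J$. By~\ref{q-conc}(a), $E$ is $(d-5)$-connected and $E'$ is $(d-4)$-connected. So $\pi_i(E',E)=0$ for $i\le d-4$. It remains to show that $\pi_{d-3}(E',E)\to\pi_{d-3}(s_L)$ is zero.

Let $H_i=D^2\times D^{d-2}\subset L$ be thin neighborhoods of the cocores of the $2$-handles. Put
\[ T_i=D^2\times\partial(D^{d-2}\times I)\subset\partial V,\qquad T'_i=D^2\times\partial(D^{d-2}\times I\times J)\subset\partial(V\times J). \]
Choose a thickened connected graph $R\subset L$ which maps onto $\pi_1L$ and meets each $H_i$ in one small disc in its frontier. Put
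\[ L_1=R\cup\bigcup H_i,\qquad Z_1=R\cup\bigcup T_i,\qquad Z_1'=(R\times J)\cup\bigcup T_i'. \]
Let $E_1=C(Z_1)/C(L_1)$ and $E_1'=C(Z_1')/C(L_1\times J)$.

The manifolds $Z_1$ and $L\cup Z_1$ are obtained from $L_1$ and $L$ by attaching the same $(d-2)$-handles, and the inclusion of the first in the second is onto on $\pi_1$. The remaining handles of $\partial V$ have index at least $d-1$. Applying~\ref{q-conc}(d) one handle at a time, and then~\ref{q-conc}(a), we find that $\pi_{d-4}E_1\to\pi_{d-4}E$ is onto. In the same way $\pi_{d-3}E'_1\to\pi_{d-3}E'$ is onto. The exact sequence
\[ \pi_{d-3}E'\lra\pi_{d-3}(E',E)\lra\pi_{d-4}E\lra0 \]
and its analogue for $E_1$ show that $\pi_{d-3}(E_1',E_1)\to\pi_{d-3}(E',E)$ is onto.

It therefore suffices to show that $\pi_{d-3}(s_{L_1})$ injects into $\pi_{d-3}(BC(Z_1'),BC(Z_1))$. Write $D^2$ as a product of two intervals, with $R$ attached at an end of the second. Use the first interval as a bicollar coordinate for $\partial(D^{d-2}\times I)$ in $\RR^{d-1}$. This embeds $T_i$ in a $d$-ball, with the attaching disc in the boundary. So $Z_1$ embeds in the union $L_1^+$ of $R$ with these balls, and $L_1\to L_1^+$ is an isotopy equivalence. The same recipe embeds $Z_1'$ in $L_1^+\times2J$. After a slight shrinking of $J$, this extends the product embedding of $Z_1\times J$. The two embeddings give the required left inverse.
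\end{proof}

\section{Connectivity estimates: Set-up}\label{sec-setup}
\begin{thm}\label{thm-main}
Let $M$ be a compact topological manifold of dimension $m\ge7$.
\begin{itemize}
\item[(i)] The map $\varphi$ of~\eqref{eqn-main} is $(m-3)$-connected.
\item[(ii)] If $M$ is $r$-connected and $1\le r\le m-4$, or if $M=S^m$ and $r=m-1$, then $\varphi$ is $(m+r-4)$-connected.
\item[(iii)] If $M=S^1\times D^{m-1}$, then $\varphi$ is not $(m-2)$-connected.
\end{itemize}
\end{thm}

This rests on the following stability theorem for topological concordances.

\begin{thm}\label{thm-stab}
Let $M$ be a compact topological manifold of dimension $d\ge7$. Then $s_M$ is $(d-3)$-connected. If $M$ is obtained from a disc by attaching handles of index at least $c\ge2$, then $s_M$ is $(d+c-5)$-connected.
\end{thm}

\begin{proof}[Proof of theorem~\ref{thm-main}, assuming theorem~\ref{thm-stab}]
By the theorem of Weiss and Williams stated in section~\ref{sec-intro}, $\varphi$ is $l$-connected if $s_{M'\times D^i}$ is $l$-connected for all $M'$ in $\sS(M)$ and all $i\ge0$. This gives (i). In (ii), each $M'$ is obtained from a disc by attaching handles of index at least $r+1$. This follows from Wall's criterion, or for spheres from the Poincar\'e conjecture. The same is then true of $M'\times D^i$, and we take $c=r+1$.

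In (iii), the monoid of homotopy automorphisms of $M$ relative to $\partial M$ is contractible. So $\pi_{m-3}\sS(M)=\pi_{m-4}\TOP(M\textup{ rel }\partial M)$. Budney and Gabai construct infinitely many linearly independent elements in this group \cite[Thm.~1.1 and its proof]{BG}. On the other hand, both terms of~\eqref{eqn-LA} are rationally trivial. For $L$-theory this is the Shaneson splitting. For $A$-theory it follows from the rational equivalence $A(S^1)\to K(\ZZ[t,t^{-1}])$ and the Bass--Heller--Swan theorem. So $\varphi$ is not injective on $\pi_{m-3}$.
\end{proof}

We prove the first assertion of theorem~\ref{thm-stab} by induction on $d$, and for fixed $d$ by induction on the degree. For a $2$-handlebody $L$ of dimension $d\ge7$, the map $s_L$ is $1$-connected, by the consequence of Igusa's theorem recalled in section~\ref{sec-intro}. Corollary~\ref{cor-descent}(i) extends this to all compact $d$-manifolds. So fix $j$ with $2\le j\le d-3$ and assume:
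\begin{itemize}
\item[($\dagger$)] the stabilization maps of all compact $d$-manifolds are $(j-1)$-connected, and if $d\ge8$, so are those of all compact $(d-1)$-manifolds.
\end{itemize}
By corollary~\ref{cor-descent}(i) again, it suffices to prove $\pi_j(s_M)=0$ for a connected $d$-dimensional $2$-handlebody $M$. Put $N=M\times I$ and $n=d+1$.

\begin{con}\label{con-lambda}
Let $L$ be a $d$-dimensional $2$-handlebody. Since $L$ has an interval factor, juxtaposition makes $s_L$ a map of connected $H$-spaces. So the fundamental group acts trivially on $\pi_j(s_L)$, and $\pi_j(s_L)=H_j(s_L)$ by ($\dagger$).

Suppose that $L$ is embedded in the interior of $N$ with a bicollar. Product with $I$ gives a bijection $\pi_0\Emb(L,M)\to\pi_0\Emb(L\times I,N)$. Indeed, by~\ref{q-emb} both sides are sets of homotopy classes of bundle maps, and over a $2$-complex these are stable. The bicollar therefore determines an isotopy class of embeddings $L\to M$, and so a homomorphism
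\[ \lambda_L\co\pi_j(s_L)\lra\pi_j(s_M). \]
It is invariant under isotopy and compatible with inclusions $L_1\subset L$. If $L$ lies in a disjoint union of balls in $N$, the embedding $L\to M$ can be chosen to land in a disjoint union of discs. In that case $\lambda_L=0$, by the Alexander trick. When $L$ lies in the boundary of a codimension zero submanifold, we direct the bicollar outwards.
\end{con}

\begin{con}\label{con-stab}
Give $N$ a Riemannian metric. For a ball $B$ in its interior, let $\rho(B)$ be $2$ plus the maximum of the distance from $\partial B$ on $B$. This is continuous in families, and $\rho(B)<\rho(B')$ if $B$ lies in the interior of $B'$. Let $N'=N\times[-\rho_0,\rho_0]$ for a large $\rho_0$. Replace $V$ by $V\times J$ and each hole $B$ by $B\times[-\rho(B),\rho(B)]$. By remark~\ref{rem-V}, this defines a stabilization map $\sV(N)\to\sV(N')$. We write $\sV_p$ for the space of $p$-simplices of $\sV(N)$.
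\end{con}

\begin{lem}\label{lem-chains}
The stabilization map of each $\sV_p$ is $(j-1)$-connected.
\end{lem}

\begin{lem}\label{lem-tau}
There is a homomorphism $\tau\co H_j\rel\sP_2(N,\emptyset)\to\pi_j(s_M)$ with the following property. For every $V$ in $\sP_2(N,\emptyset)$ and every $d$-dimensional $2$-handlebody $L\subset\partial V$, its composition with $H_j(s_L)\to H_j\rel\sP_2(N,\emptyset)$ is $\lambda_L$.
\end{lem}

Forgetting the holes gives a map $\sV_0\to\sP_2(N,\emptyset)$. So $\tau$ is also defined on $H_j\rel\sV_0$.

\begin{lem}\label{lem-faces}
The two face maps $H_j\rel\sV_1\to H_j\rel\sV_0$ have the same composition with $\tau$.
\end{lem}

\begin{proof}[Proof of theorem~\ref{thm-stab}, assuming lemmas~\ref{lem-chains}, \ref{lem-tau} and~\ref{lem-faces}]
By lemma~\ref{lem-chains} and the spectral sequence of the skeleton filtration, the coequalizer of the two face maps is $H_j\rel\sV(N)$. This group is zero by theorem~\ref{thm-contractible}, applied to $N$ and $N'$. By lemma~\ref{lem-faces}, $\tau$ vanishes on $H_j\rel\sV_0$.

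Now take no holes, let $V$ be a slightly shrunken copy of $M\times I$, and let $L$ be its upper face. Then $\lambda_L$ is an isomorphism which factors through $\tau$. Hence $\pi_j(s_M)=0$, and the induction is complete.

For the second assertion, let $\sK_c$ be the class of $d$-manifolds obtained from a disc by attaching handles of index at least $c$. The case $c=2$ has just been proved. Let $c\ge3$ and assume the assertion for $\sK_{c-1}$. For $M\in\sK_c$ we use induction on the top index and the number of handles of that index, starting with the disc. Apply proposition~\ref{prop-descent} to the last handle. If $|S|=1$, then $M_S$ is a member of $\sK_c$ with one handle fewer, so $s_{M_S}$ is $(d+c-5)$-connected. If $|S|>1$, then $M_S\in\sK_{c-1}$, so $s_{M_S}$ is $(d+c-6)$-connected. These terms occur only in positive simplicial degrees. Hence the realization $s_M$ is $(d+c-5)$-connected.
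\end{proof}

\section{Connectivity estimates: Proofs}\label{sec-proofs}
For $d=7$ we need a substitute for the second half of ($\dagger$).

\begin{lem}\label{lem-six}
If $Y$ is a closed simply connected smoothable spin $6$-manifold, then $s_Y$ is $3$-connected.
\end{lem}

\begin{proof}
Choose a handle decomposition without $1$-handles. Proposition~\ref{prop-descent} reduces the claim to spin manifolds obtained from $D^6$ by attaching $2$-handles. Such a manifold $L$ is a boundary connected sum of copies of $S^2\times D^4$. So $D^6$ is obtained from $L$ by attaching $3$-handles, and $BC(L)\simeq C(D^6)/C(L)$. The smooth analogue of this quotient has a $4$-connected stabilization map by~\ref{q-conc}(c). The comparison maps in dimensions $6$ and $7$ are $3$-connected by~\ref{q-conc}(b).
\end{proof}

\begin{proof}[Proof of lemma~\ref{lem-chains}]
We specify a chain in four stages. By isotopy extension this gives a tower of fibrations, compatible with stabilization, and it suffices to examine the fibers. We use the description of $\sV$ in remark~\ref{rem-V}. Note that $j-1\le d-4$.

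\emph{The holes.} We choose these from the outside inwards. The space of $l$ disjoint balls in an $n$-manifold maps, after a contractible choice of centers, to the space of configurations of $l$ points. The homotopy fiber is a product of copies of the space of balls about the origin of $\RR^n$. This is $BC(S^{n-1})$, which is $(n-3)$-connected by~\ref{q-conc}(a). Stabilization of configuration spaces is $(n-1)$-connected, by general position. So at this stage the stabilization map is $(d-2)$-connected.

\emph{The boundaries of the holes.} For each hole $B$ of the chain we choose $P$ in $\sP_2(\partial B,\emptyset)$. Its frontier $\partial P$ is a closed simply connected spin $(d-1)$-manifold. So $s_{\partial P}$ is $(j-1)$-connected, by ($\dagger$) or lemma~\ref{lem-six}. Corollary~\ref{cor-thick} applies through degree $d-4$.

\emph{The layers.} For each hole $B'$ which is not a hole of $x_0$, let $Z$ be the closed complement in $B'$ of the smaller holes. We choose $X$ in $\sP_3(Z,P\cup P')$, where $P'$ lies in $\partial B'$ and $P$ in the rest of $\partial Z$, subject to $\hd(X,P)\le2$. Here $X$ and the components of its faces are simply connected. By Smale's theorem on minimal handle decompositions, the extra condition says that $H_2(X,P)$ is free and the higher groups vanish. So it selects corresponding components before and after stabilization. Proposition~\ref{prop-thick}, corollary~\ref{cor-thick} and ($\dagger$) give what we need, since $n-5=d-4$.

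\emph{The outside.} We choose $V_p$ in $\sP_2(\overline{N\smin U_p},P_p)$. The same argument applies, and here corollary~\ref{cor-thick} is valid through degree $d-3$.

In the last three stages, the connectivity hypothesis on $Z\times J\subset Z'$ holds. In the second stage the inclusion is that of a bicollar of the equator in a sphere. In the others it follows from the fact that deleting balls from an $n$-manifold gives an $(n-1)$-connected inclusion.
\end{proof}

\begin{proof}[Proof of lemma~\ref{lem-tau}]
Write $\sP=\sP_2(N,\emptyset)$. For $V\in\sP$ choose a product decomposition $V\cong L_V\times I$, with $L_V\subset\partial V$ a $2$-handlebody. Since $j\le n-4$, proposition~\ref{prop-thick} and lemma~\ref{lem-double} give an isomorphism
\[ \pi_j(s_{L_V})\lra\pi_j\rel(\sP,V). \]
Let $\tau_V$ be its inverse followed by $\lambda_{L_V}$.

The complement of $L_V$ in $\partial V$ has a $2$-dimensional spine. So any $d$-dimensional $2$-handlebody $L\subset\partial V$ can be isotoped into $L_V$. It follows that $\tau_V$ restricts to $\lambda_L$ on $\pi_j(s_L)$. This property characterizes $\tau_V$, which therefore does not depend on the decomposition.

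A path in $\sP$ is given by an ambient isotopy, and the $\lambda_L$ are invariant under isotopy. So the $\tau_V$ are compatible with all changes of base point, including the action of $\pi_1\sP$. The stabilization map of $\sP$ is $(j-1)$-connected by proposition~\ref{prop-thick}, corollary~\ref{cor-thick} and ($\dagger$). By the relative Hurewicz theorem, the $\tau_V$ define a homomorphism on $H_j\rel\sP$.
\end{proof}

\begin{proof}[Proof of lemma~\ref{lem-faces}]
Corollary~\ref{cor-thick}, the Hurewicz theorem and corollary~\ref{cor-descent}(ii) have the following consequence, for any $Z$ of dimension $n$.
\begin{itemize}
\item[($*$)] $H_j\rel\sP_2(Z,A)$ is generated by the images of groups $H_j(s_L)$, where $L$ is a $2$-handlebody in the interior of the frontier of some element.
\end{itemize}

Fix a chain $\xi=(x_0\le x_1)$. By lemma~\ref{lem-chains} and the Hurewicz theorem, it is enough to check the claim on generators of $\pi_j\rel(\sV_1,\xi)$. The stabilization map for holes is $j$-connected, so we may keep $U_1$ fixed. The space of chains with this $U_1$ fibers over the space $\sI$ of their restrictions to $U_1$. The fiber through $\xi$ is
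\[ \sF=\sP_2(\overline{N\smin U_1},P_1). \]
Choose an exterior collar $\partial U_1\times[0,3]$ in which $V_1$ is a product. Let $U^+$ and $U^{++}$ be the unions of $U_1$ with the parts of the collar up to $1$ and $2$. Let $\sL$ be the component of $\xi$ in the space of chains which have the given $U_1$ and agree with $\xi$ outside $U^+$. In its stabilized version we require agreement outside $U^+\times[-\rho_0,\rho_0]$.

The fiber of $\sL\to\sI$ is a union of components of $\sP_3(\partial U_1\times I,P_1\times\partial I)$. Its stabilization map is $(j-1)$-connected on the component of $\xi$ and injective on components. So $\pi_j\rel\sL\to\pi_j\rel\sI$ is onto. Consequently $\pi_j\rel(\sV_1,\xi)$ is generated by the images of $\pi_j\rel\sF$ and $\pi_j\rel\sL$.

For $\sF$ we use ($*$). A $2$-handlebody $L$ in the frontier of $V_1$ lies in both $\partial V_0$ and $\partial V_1$. On $H_j(s_L)$, both compositions are equal to $\lambda_L$.

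For $\sL$ we show that both compositions are zero. Since $\hd(V_1,P_1)\le2$, the fixed part of $V_1$ outside $U^+$ is a regular neighborhood of $(P_1\times1)\cup K$. Here $K$ is a $2$-complex which meets the collar in $K_0\times[1,3]$, with $\dim K_0\le1$. Choose an ambient isotopy, fixed on $U^+$, which shrinks this part to a thin regular neighborhood. Afterwards $V_1$ meets $\partial U^{++}$ in a $1$-handlebody $A$.

Apply this one isotopy to all chains in $\sL$, and its product with $[-\rho_0,\rho_0]$ in the stabilized version. For $i=0,1$, the intersection $V_i\cap U^{++}$ is then homeomorphic to $V_i\cap U^+$. This is a $2$-handlebody with one simply connected component in each ball. As $\hd(A)\le1$, we have $\hd(V_i\cap U^{++},A)\le2$. So the two maps $\sL\to\sP_2(N,\emptyset)$ given by $V_0$ and $V_1$ factor through $\sP_2(U^{++},A)$, up to a homotopy compatible with stabilization. By ($*$), the values of $\tau$ on their images are sums of values of homomorphisms $\lambda_L$ with $L\subset U^{++}$. These are zero by construction~\ref{con-lambda}.
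\end{proof}

\begin{rem}\label{rem-top}
Two steps are needed only for $j=d-3$, the degree in which we disagree with \cite{LM}. One is the proof of lemma~\ref{lem-double} after its first paragraph. The other is the shrinking of $V_1$ just above: for $j\le d-4$, corollary~\ref{cor-thick} applies directly to $\sP_3(U^+,P_1\times1)$. Without these two steps one obtains theorem~\ref{thm-stab} and parts (i) and (ii) of theorem~\ref{thm-main}, with each bound lowered by one.
\end{rem}

\appendix
\section{General position for lines}\label{sec-gp}
We use the notation from the proof of lemma~\ref{lem-straight}.

\begin{lem}\label{lem-gp}
After arbitrarily small ambient isotopies of the individual $e_v$, fixed on $Z$, the graph $\Gamma$ has no cycles and its simple paths have bounded length.
\end{lem}

\begin{proof}
Let $\bar e\co D\times I\to\Sigma$ be the $\Sigma$-coordinate of $e$. Consider tuples $(a_1,b_1,\dots,a_l,b_l)$ of distinct points of $D\times I$ outside $e^{-1}(Z)$, such that $b_i$ and $a_{i+1}$ have the same $D$-coordinate. We impose this either cyclically, for any $l\ge1$, or linearly, for $l=d$. The tuples form manifolds with corners, of dimension $l(p+2)$ in the cyclic case and $l(p+2)+p$ in the linear case. Both numbers are less than $ld$, because $p\le d-3$.

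Call a tuple \emph{bad} if $\bar e(a_i)=\bar e(b_i)$ for all $i$. A cycle in $\Gamma$, or a sufficiently long simple path, gives a bad tuple. The families of ambient isotopies fixed on $Z$, one for each $v$, form a completely metrizable space. For a compact set of tuples, the absence of bad ones is an open condition on that space. By Baire's theorem it suffices to show that it is also a dense condition. We may cover the compact set by finitely many small pieces and treat them one after the other.

So suppose that the $2l$ points range over small disjoint cubes. We may assume that the cubes for $a_i$ and $b_i$ are mapped by $\bar e$ into a common chart $\RR^d$ of $\Sigma$, since otherwise a small enough piece has no bad tuples. We may also assume that the image of each cube lies in a flattening chart for the relevant $e_v$, contained in $(\RR^d\times I)\smin Z$. For cubes belonging to the same $v$ these charts can be taken disjoint.

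A flattening chart is contractible. By~\ref{q-KS}, a small isotopy supported in it makes the embedding of the cube PL. A further small isotopy translates the image of the cube for $a_i$ by any prescribed small vector $w_i\in\RR^d$. Before translation, the map
\[ (a_1,b_1,\dots,a_l,b_l)\longmapsto\big(\bar e(b_i)-\bar e(a_i)\big)_i\in\RR^{ld} \]
is PL on a polyhedron of dimension less than $ld$. If $(w_1,\dots,w_l)$ lies outside its image, no bad tuple remains in the piece.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BP} B. Botvinnik and N. Perlmutter, \emph{Stable moduli spaces of high-dimensional handlebodies}, J. Topol. 10 (2017).
\bibitem{Bryant} J. L. Bryant, \emph{Approximating embeddings of polyhedra in codimension three}, Trans. Amer. Math. Soc. 170 (1972).
\bibitem{BG} R. Budney and D. Gabai, \emph{On the automorphism groups of hyperbolic manifolds}, arXiv:2303.05010.
\bibitem{BL} D. Burghelea and R. Lashof, \emph{The homotopy type of the space of diffeomorphisms I, II}, Trans. Amer. Math. Soc. 196 (1974).
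\bibitem{BLR} D. Burghelea, R. Lashof and M. Rothenberg, \emph{Groups of automorphisms of manifolds}, Lecture Notes in Math. 473, Springer, 1975.
\bibitem{DV} R. Daverman and G. Venema, \emph{Embeddings in manifolds}, Grad. Stud. Math. 106, Amer. Math. Soc., 2009.
\bibitem{DHI} D. Dugger, S. Hollander and D. Isaksen, \emph{Hypercovers and simplicial presheaves}, Math. Proc. Cambridge Philos. Soc. 136 (2004).
\bibitem{DI} D. Dugger and D. Isaksen, \emph{Topological hypercovers and $\mathbb A^1$-realizations}, Math. Z. 246 (2004).
\bibitem{Edwards} R. D. Edwards, \emph{The equivalence of close piecewise linear embeddings}, General Topology Appl. 5 (1975).
\bibitem{EK} R. D. Edwards and R. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971).
\bibitem{GRW} S. Galatius and O. Randal-Williams, \emph{Stable moduli spaces of high-dimensional manifolds}, Acta Math. 212 (2014).
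\bibitem{GoodwillieThesis} T. Goodwillie, \emph{A multiple disjunction lemma for smooth concordance embeddings}, Mem. Amer. Math. Soc. 86 (1990).
\bibitem{GoodwillieCalc} T. Goodwillie, \emph{Calculus I: The first derivative of pseudoisotopy theory}, $K$-Theory 4 (1990).
\bibitem{GK} T. Goodwillie and J. Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. 8 (2015).
\bibitem{GKW} T. Goodwillie, J. Klein and M. Weiss, \emph{A Haefliger style description of the embedding calculus tower}, Topology 42 (2003).
\bibitem{GKK} T. Goodwillie, M. Krannich and A. Kupers, \emph{Stability of concordance embeddings}, arXiv:2207.13216.
\bibitem{GW} T. Goodwillie and M. Weiss, \emph{Embeddings from the point of view of immersion theory II}, Geom. Topol. 3 (1999).
\bibitem{Hudson} J. F. P. Hudson, \emph{Concordance, isotopy, and diffeotopy}, Ann. of Math. 91 (1970).
\bibitem{Igusa} K. Igusa, \emph{The stability theorem for smooth pseudoisotopies}, $K$-Theory 2 (1988).
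\bibitem{KS} R. Kirby and L. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Stud. 88, Princeton, 1977.
\bibitem{Krannich} M. Krannich, \emph{A homological approach to pseudoisotopy theory I}, arXiv:2002.04647.
\bibitem{KRW} M. Krannich and O. Randal-Williams, \emph{Diffeomorphisms of discs and the second Weiss derivative of $B\textup{Top}(-)$}, arXiv:2109.03500.
\bibitem{LM} J. Lobo Fernandes and S. Mu\~noz-Ech\'aniz, \emph{Diffeomorphism groups of solid tori and the rational pseudoisotopy stable range}, arXiv:2602.08140.
\bibitem{MW} I. Madsen and M. Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007).
\bibitem{Melikhov} S. Melikhov, \emph{Singular link concordance implies link homotopy in codimension $\ge3$}, arXiv:1810.08299.
\bibitem{Miller} R. T. Miller, \emph{Approximating codimension 3 embeddings}, Ann. of Math. 95 (1972).
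\bibitem{Nachbin} L. Nachbin, \emph{Topology and order}, Van Nostrand, 1965.
\bibitem{Quillen} D. Quillen, \emph{Homotopy properties of the poset of nontrivial $p$-subgroups of a group}, Adv. Math. 28 (1978).
\bibitem{Rushing} T. B. Rushing, \emph{Topological embeddings}, Academic Press, 1973.
\bibitem{Sieb} L. Siebenmann, \emph{Deformation of homeomorphisms on stratified sets}, Comment. Math. Helv. 47 (1972).
\bibitem{Stallings} J. Stallings, \emph{On topologically unknotted spheres}, Ann. of Math. 77 (1963).
\bibitem{Wald} F. Waldhausen, \emph{Algebraic $K$-theory of spaces, a manifold approach}, CMS Conf. Proc. 2, Amer. Math. Soc., 1982.
\bibitem{WallThick} C. T. C. Wall, \emph{Classification problems in differential topology IV: Thickenings}, Topology 5 (1966).
\bibitem{WallConn} C. T. C. Wall, \emph{Geometrical connectivity I}, J. London Math. Soc. 3 (1971).
\bibitem{WW} M. Weiss and B. Williams, \emph{Automorphisms of manifolds and algebraic $K$-theory: Part III}, Mem. Amer. Math. Soc. 231 (2014).
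\end{thebibliography}

\end{document}
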